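# A combination theorem for cubulated surface-by-free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a combination theorem for virtually special hyperbolic surface-by-free groups amalgamated along the fibre subgroup, which is not quasiconvex. It cubulates the extensions defined by high powers of arbitrary independent pseudo-Anosov maps and by random subgroups. It also cubulates all but finitely many rank-two extensions of any given coboundedness. Separately, we remove the homology and thickness hypotheses from the cubulation theorem of Manning, Mj and Sageev.

## 1. Introduction

Let $S$ be a closed oriented surface of genus at least two, $N=\pi_1(S,p)$, and $\mathcal C$ the curve graph with a base vertex $o$. For $Q\le \mathrm{Mod}(S)$ let $E_Q$ be its preimage in $\mathrm{Mod}(S,p)$, so that
$$1\to N\to E_Q\to Q\to 1 .$$

Call $Q$ *Schottky* if it is free of finite rank (possibly 0 or 1) and $q\mapsto qo$ is a quasi-isometric embedding. Its limit set is $\partial Q\subset\partial\mathcal C$. Up to index two, these $E_Q$ are exactly the hyperbolic extensions of $N$ by free groups [FM, KL, H1].

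Call a Schottky group $Q$ *good* if $E_Q$ is virtually compact special. Equivalently, $E_Q$ acts properly and cocompactly on a CAT(0) cube complex [Ag, BW]. Question 1.1 of [MMS] asks whether every Schottky group is good, and in particular whether $E_Q$ is linear.

### Previous results

Groups of rank at most one are good [BW, Du, Ag]. In higher rank, the best result I know is [MMS, Theorem 1.9]. It says that $Q$ is good if it acts cocompactly on an isometrically embedded tree of non-separating curves in $\mathcal C$ such that:

* distinct neighbours of a vertex $a$ are far apart in $\mathcal C(S\setminus a)$;
* all the curves are homologous;
* all further subsurface projections are bounded by some $R$ (thickness).

Here "far" depends on $R$, the valence and the genus. Theorem 8.4 of [MMS] is a variant for multicurves, with cobounding and "balanced" hypotheses. Mj and Nag [MN] cubulate the non-hyperbolic groups obtained by drilling curves out of fibres. To my knowledge, the question was open even for the original examples of Mosher [Mo], generated by high powers of pseudo-Anosov maps.

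### New results

Let $\Gamma$ be a finite connected graph with a subgroup $Q_v\le\mathrm{Mod}(S)$ at each vertex. Regard it as a graph of groups with trivial edge groups. Choose a mapping class $f_e$ for each oriented edge, with $f_{\bar e}=f_e^{-1}$. A word $q_0e_1q_1\cdots e_mq_m$ along a path then has the *value* $q_0f_{e_1}q_1\cdots f_{e_m}q_m$. Taking values is a homomorphism from the fundamental group of the graph of groups to $\mathrm{Mod}(S)$.

**Theorem A (combination).** *Suppose each $Q_v$ is a good Schottky group. For each oriented edge $e$, with initial vertex $v$, fix $\lambda_e\in\partial\mathcal C\setminus\partial Q_v$, so that distinct oriented edges at $v$ give distinct $Q_v$-orbits. Then there are neighbourhoods $O_e$ of $\lambda_e$ in $\mathcal C\cup\partial\mathcal C$ with the following property. If $f_eo\in O_e$ for all $e$, the homomorphism above is an isomorphism onto a good Schottky group.*

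**Corollary B.**

1. *For any independent pseudo-Anosov classes $\phi_1,\dots,\phi_n$, the group $\langle\phi_1^{m_1},\dots,\phi_n^{m_n}\rangle$ is good whenever all $m_i$ are large enough.*
2. *Let $\mu$ be a probability measure on $\mathrm{Mod}(S)$ whose support generates a semigroup containing two independent pseudo-Anosov classes. Then $n$ independent $\mu$-random walks of length $k$ generate a good Schottky group with probability tending to $1$ as $k\to\infty$.*
3. *If $Q_1,Q_2$ are good and $h$ is pseudo-Anosov with no fixed point in $\partial Q_1\cup\partial Q_2$, then $\langle Q_1,h^mQ_2h^{-m}\rangle$ is good for large $m$.*

By (3), any two closed orientable hyperbolic 3-manifolds with fibre $S$ can be glued along fibres so that the fundamental group is hyperbolic and virtually special.

Fix a locally finite Cayley graph of $\mathrm{Mod}(S)$. Call $Q$ *$\kappa$-cobounded* if it preserves a nonempty connected subgraph $W$ whose path metric satisfies $d_W(g,h)\le\kappa\, d_{\mathcal C}(go,ho)+\kappa$. Every Schottky group is $\kappa$-cobounded for some $\kappa$, as any $Q$-cocompact $W$ shows. The property passes to subgroups and conjugates.

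**Theorem C (finiteness).** *Fix $S,\kappa,n$. Up to conjugacy, only finitely many $\kappa$-cobounded Schottky groups of rank at most $n$ fail to be good while all their proper free factors are good. Consequently:*

1. *All but finitely many conjugacy classes of $\kappa$-cobounded Schottky groups of rank two are good.*
2. *There is $\ell$ such that a $\kappa$-cobounded Schottky group of rank at most $n$ is good if all its non-trivial elements have dilatation at least $\ell$.*

The last theorem directly strengthens the main theorem of [MMS].

**Theorem D (tight trees).** *Let a Schottky group $Q$ act freely and cocompactly on a tree $T$. Suppose each vertex $v$ is assigned, equivariantly, an isotopy class of connected proper essential subsurface $Y_v\subset S$, not an annulus or a pair of pants, such that:*

1. *for adjacent $v,w$, one can arrange $\partial Y_w\subset\operatorname{int}Y_v$ and $\partial Y_v\subset\operatorname{int}Y_w$, and no curve of $\partial Y_v$ is isotopic to a curve of $\partial Y_w$;*
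2. *$d_{Y_v}(\partial Y_u,\partial Y_w)\ge 80$ for distinct neighbours $u,w$ of $v$.*

*Then $Q$ is good.*

Taking $Y_v$ to be the complement of a non-separating curve gives [MMS, Theorem 1.9] without the homology and thickness hypotheses, and with a universal constant. For multicurves, the cobounding and balanced hypotheses disappear too.

Whenever $Q$ is good, $E_Q$ is linear over $\mathbb Z$ [HW]. If $Q$ is also malnormal, it is separable in $\mathrm{Mod}(S)$ by the criterion of Hagen and Sisto [HS]. I do not prove that every Schottky group is good.

### Method and credit

We show that a single quasiconvex codimension-one subgroup suffices, adapting an argument of Groves and Manning for 3-manifolds [GM]. So our walls can be immersed, whereas those of [MMS] are embedded. Building walls from "treads" lying in fibres is the idea of [MMS]. Cutting treads out of finite covers and using two copies of each vertical piece goes back to the cut-and-cross-join surfaces of [CLR, Du]. The main new ingredient is Proposition 5.4, which builds treads satisfying a Klein–Maskit ping-pong condition.

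## 2. Background

Fix a hyperbolic metric on $S$, with universal cover $\mathbb H$ and circle at infinity $\mathbb S$. The action of $N$ on $\mathbb S$ extends to $\mathrm{Mod}(S,p)$. A *lift* of a mapping class is a preimage in $\mathrm{Mod}(S,p)$. Homology has coefficients in $\mathbb F=\mathbb Z/2$, and "special" means compact special. A subgroup of $N$ is *bordered* if it is finitely generated and of infinite index.

**(F1)** If $Q$ is Schottky, bordered subgroups are quasiconvex in $E_Q$ [DKL, Theorem 1.3].

**(F2)** A hyperbolic group with a quasiconvex codimension-one subgroup acts cocompactly on a CAT(0) cube complex, with unbounded orbits and quasiconvex cell stabilizers [Sa], [GM, Corollary C].

**(F3)** A hyperbolic group acting cocompactly on a CAT(0) cube complex with quasiconvex, virtually special cell stabilizers is virtually special [GM, Theorem D]. For trees this is Wise's hierarchy theorem.

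**(F4)** If a cover of $S$ has finitely generated fundamental group, every compact subset of it embeds in an intermediate finite cover [Sc].

**(F5)** The boundary $\partial\mathcal C$ is the space of minimal filling laminations. If curves or laminations $\mu_k$ converge to $\lambda\in\partial\mathcal C$, every Hausdorff accumulation point of $(\mu_k)$ contains $\lambda$ [Kl, H2].

For $\lambda\in\partial\mathcal C$, write $x\sim_\lambda y$ if $x=y$ or the geodesic $xy$ crosses no leaf of the lift $\tilde\lambda$. This is an equivalence relation on $\mathbb S$. A class is a singleton, the vertex set of a complementary ideal polygon, or the pair of ends of a *generic* leaf, meaning one that bounds no polygon. The convex hulls of the non-singleton classes partition $\mathbb H$. Points of these classes are *$\lambda$-endpoints*. By (F5), if $\zeta_k\to\zeta$ and $x_k\sim_{\zeta_k}y_k$, then limits satisfy $x\sim_\zeta y$.

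**(F6)** Distinct points of $\partial\mathcal C$ have no common endpoints, and no $\lambda$-endpoint lies in the limit set of a bordered subgroup.

Both statements hold because half-leaves are dense. For the second, use (F4) to embed the convex core in a finite cover, where the lift of $\lambda$ is still minimal and filling.

**(F7)** For Schottky $Q$, the inclusion $N\to E_Q$ extends continuously to an equivariant surjection $\pi_Q:\mathbb S\to\partial E_Q$ [Mi]. Distinct points $x,y$ have the same image exactly when $x\sim_\zeta y$ for some $\zeta\in\partial Q$ [MR, Theorem 3.5].

## 3. One wall is enough

In this section $Q$ is Schottky and $G=E_Q$.

**Lemma 3.1.** *If $H\le G$ is quasiconvex of infinite index, then $[N:H\cap N]=\infty$ and $H$ is virtually special.*

*Proof.* A finite-index subgroup of $N$ has limit set $\partial G$, and a quasiconvex subgroup with full limit set has finite index. This gives the first claim.

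For the second we follow Bieri and Strebel [BS]. Choose a finite presentation of $H$ on generators $t_i$, which lift a basis of the image of $H$ in $Q$, and $x_j\in H\cap N$. Each relator is freely a product of conjugates $x_{j,u}=ux_ju^{-1}$ and their inverses, where $u$ lies in a fixed finite ball $U$ of the free group on the $t_i$.

Let $A\le H\cap N$ be generated by the $x_{j,u}$ with $u\in U$, and let $A_i$ be generated by those with $u,t_iu\in U$. Form the multiple HNN extension of $A$ in which $t_i$ conjugates $A_i$ as it does in $H$. There $x_{j,u}=ux_{j,1}u^{-1}$, by induction on $|u|$. So it is generated by the $t_i$ and $x_j$ and satisfies the relators, and its natural map to $H$ is an isomorphism. The groups $A$ and $A_i$ are free, and quasiconvex by (F1). Apply (F3). ∎

For an $N$-set $\Omega$ put
$$M(\Omega)=H_1(N;\mathbb F[\Omega])=H_1(\Sigma_\Omega),\qquad \Sigma_\Omega=N\backslash(\mathbb H\times\Omega).$$
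This is the direct sum, over the orbits, of the first homology of a stabilizer. If $\Omega$ is a $G$-set, then $G$ acts on $M(\Omega)$.

Recall that $H$ has *codimension one* if some $W\subset G/H$ is infinite and co-infinite, with $gW\triangle W$ finite for all $g$.

**Proposition 3.2.** *The following are equivalent.*

(a) *$Q$ is good.*

(b) *$G$ has a quasiconvex codimension-one subgroup.*

(c) *For some quasiconvex $H$ of infinite index, $M(G/H)$ has a non-zero $G$-invariant element $z$.*

*In that case $z$ can be chosen to have zero intersection number with every closed curve in $\Sigma_{G/H}$.*

*Proof.* Given (a), the stabilizer of an essential half-space gives (b). Given (b), the cell stabilizers in (F2) have infinite index, so Lemma 3.1 and (F3) give (a).

Let $H$ be quasiconvex of infinite index and $V=\mathbb F[G/H]$. Then $V^N=0$ by Lemma 3.1. Inflation–restriction and Poincaré duality give
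$$H^1(G;V)\cong H^1(N;V)^G\cong M(G/H)^G .$$

Given $W$ as in the definition of codimension one, $g\mapsto 1_W+1_{gW}$ is a non-trivial cocycle in $V$, which proves (c). It is a coboundary in $\mathbb F^{G/H}$. So its class dies under $H^1_c(\Sigma_{G/H})\to H^1(\Sigma_{G/H})$, which is the final assertion.

Conversely, let $c$ be a non-trivial cocycle in $V$. Let $G$ act on $G/H\times\mathbb F$ by $g(x,t)=(gx,\,t+c(g)(gx))$. If this action is transitive, the subset $G/H\times\{0\}$ shows that an index-two subgroup of $H$ has codimension one. Otherwise the graph of some function $1_W$ is invariant. Then $c(g)=1_W+1_{gW}$, and $W$ is neither finite nor cofinite because $c$ is non-trivial. ∎

Now let $Q$ act on a tree $T$ with unbounded orbits, and let $T'$ be the barycentric subdivision. A *graph over $T$* is a $G$-graph $X$ with finitely many orbits of cells, together with an equivariant map $X\to T'$ taking vertices to vertices and edges to edges. For a cell $\sigma$ of $T'$, let $X_\sigma$ be the $N$-set of cells over it.

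**Lemma 3.3.** *The group $Q$ is good if there is a graph $X$ over $T$ such that:*

1. *$X$ is a forest whose components have quasiconvex stabilizers;*
2. *vertex stabilizers meet $N$ in subgroups of infinite index in $N$;*
3. *$M(X_\epsilon)\to M(X_v)$ is injective whenever $v$ is an endpoint of an edge $\epsilon$ of $T'$;*
4. *there is a $G$-equivariant family of non-zero classes $z_\sigma\in M(X_\sigma)$ compatible with these maps.*

*Proof.* Let $\Omega$ be the set of components of $X$. Since $X$ is a forest, its augmented chain complex is a short exact sequence ending in $\mathbb F[\Omega]$. This gives an exact sequence
$$\bigoplus_\epsilon M(X_\epsilon)\xrightarrow{\ \partial\ }\bigoplus_v M(X_v)\longrightarrow M(\Omega).$$
By (4), all $z_v$ have the same image $z$, and it is $G$-invariant.

A non-zero element of the first term is supported on a finite subforest of $T'$. By (3), its boundary is non-zero at every leaf of that subforest, so at two or more vertices. Hence $z_v\notin\operatorname{im}\partial$, and $z\neq0$. So $z$ has a non-zero invariant component in $M(G/H)$ for some component stabilizer $H$.

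Suppose $H$ had finite index. Then $H\cap N$ is finitely generated and, by (2), fixes no vertex. Its minimal subtree in the component is $H$-invariant and finite modulo $H\cap N$. As $N$ acts trivially on $T'$, the image of this subtree in $T'$ is finite and $H$-invariant, a contradiction. Now apply Proposition 3.2. ∎

To check quasiconvexity we use the following notation. Choose orbit representatives $\sigma_i$ for the cells of $X$, and give the cell $g\sigma_i$ the *coset* $[g\sigma_i]=g\operatorname{Stab}(\sigma_i)\subset G$. Because there are finitely many orbits:

* the coset of an edge lies uniformly near the cosets of its endpoints;
* the cosets of the cells of a component lie in a bounded neighbourhood of the stabilizer of that component;
* the cosets are uniformly quasiconvex if the cell stabilizers are quasiconvex.

## 4. Proof of Theorem D

All subsurfaces here are connected and essential, and are not annuli or pairs of pants. Write $d_Y(a,b)$ for the diameter in $\mathcal C(Y)$ of the union of the subsurface projections. Two subsurfaces *overlap* if the boundary of each cuts the other.

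The projection of a multicurve has diameter at most 3 [MM, §2]. Hence adjacent vertices of the pants graph have $d_Y\le6$: either a common curve cuts $Y$, or $Y$ is the support of the elementary move.

We use Behrstock's inequality with Leininger's constants [Be], [Ma, §2]. If $Y,Z$ overlap and a multicurve $a$ cuts both, then
$$d_Y(a,\partial Z)\ge10\ \Longrightarrow\ d_Z(a,\partial Y)\le4. \tag{4.1}$$

**The graph.** Assume $Q\ne1$ and put $G=E_Q$. The vertices of $X$ over $v$ are the *sides*: the components of the preimage of $\partial Y_v$ in $\mathbb H$. The vertices over the midpoint of $vw$ are the *treads*: the components of the preimage of $Y_v\cap Y_w$. Join a side over $v$ to the unique tread over $vw$ that it bounds. This is a graph over $T$ with bordered cell stabilizers.

We have $\partial(Y_v\cap Y_w)=\partial Y_v\sqcup\partial Y_w$. Since $Y_v$ and $Y_w$ are connected, every component of $Y_v\cap Y_w$ has boundary of both types. So $H_1(\partial Y_v)\to H_1(Y_v\cap Y_w)$ is injective, and $[\partial Y_v]$ and $[\partial Y_w]$ have the same image. Conditions (2)–(4) of Lemma 3.3 follow. It remains to check (1).

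**Subsurfaces of $S\setminus p$.** Fix the base lift $\tilde p$ of $p$. Given a side $\beta$ over $v$, isotope $Y_v$ so that the lifted isotopy makes $\beta$ pass through $\tilde p$. Let $Y_\beta\subset S\setminus p$ be a compact core of the interior of the result. By the Birman exact sequence, its isotopy class in $S\setminus p$ is well defined, and $Y_{g\beta}=gY_\beta$. Forgetting $p$ identifies $\mathcal C(Y_\beta)$ with $\mathcal C(Y_v)$.

Let $\beta\ne\beta'$ be sides of a tread over $vw$, with $\beta$ over $v$. We claim that
$$Y_\beta\text{ and }Y_{\beta'}\text{ overlap, and }\ d_{Y_\beta}(\partial Y_{\beta'},\partial Y_w)\le3. \tag{4.2}$$

Isotope so that $\tilde p$ is interior to the tread. Then $Y_\beta$ is $Y_v$ minus a collar $A_\beta\subset Y_v\cap Y_w$ of a boundary curve, where the lift of the collar along $\beta$ contains $\tilde p$. Let $c_\beta$ be the inner boundary of $A_\beta$, and define $c_{\beta'}$ likewise. Since $A_\beta\setminus p$ is a pair of pants, $c_\beta$ is the only essential non-peripheral curve of $Y_v\setminus p$ that does not cut $Y_\beta$.

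The curve $c_{\beta'}$ is essential and non-peripheral in $Y_v\setminus p$, and it is not isotopic to $c_\beta$. If $\beta'$ is over $w$, this follows by forgetting $p$. If $\beta'$ is over $v$, an isotopy would carry $A_{\beta'}$ to $A_\beta$ rel $p$, and lifting it would give $\beta'=\beta$. So $c_{\beta'}$ cuts $Y_\beta$, and symmetrically $c_\beta$ cuts $Y_{\beta'}$. Finally, $\partial Y_{\beta'}$ and $\partial Y_w$ have intersection number zero. This proves (4.2).

**$X$ is a forest.** We use the usual chaining of (4.1), as in [CLM]. Let $\beta_0,\dots,\beta_k$ be the successive sides on a reduced path. Write $Y_j=Y_{\beta_j}$, $d_j=d_{Y_j}$ and $a_j=\partial Y_j$. The two treads next to $\beta_j$ lie over different edges of $T$, so (4.2) gives $d_j(a_{j-1},a_{j+1})\ge 74$.

By induction on $|i-j|$, the subsurfaces $Y_i,Y_j$ overlap for $i\neq j$, and
$$d_j(a_i,a_{j-1})\le4\quad(i<j),\qquad d_j(a_i,a_{j+1})\le4\quad(i>j). \tag{4.3}$$
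Indeed, if $i\le j-2$, the inductive hypothesis gives $d_{j-1}(a_i,a_j)\ge70$. So $a_i$ and $a_j$ intersect, and (4.1) gives $d_j(a_i,a_{j-1})\le 4$. The other case is symmetric. In particular the $\beta_j$ are distinct, so $X$ is a forest.

**Paths are short.** Let $H$ stabilize the component of a fixed side $\beta_0$, and suppose $\beta_k=h\beta_0$. Fix a pants decomposition $P_0\supset a_0$ of $S\setminus p$. There is a path $P_0,\dots,P_m=hP_0$ in the pants graph with $m=O(|h|_G)$.

For $0<j<k$, the quantity $d_j(P_t,a_{j-1})$ starts at most 7, ends at least 67, and changes in steps of at most 6. Choose $t_j$ where it lies in $[20,30]$. By (4.3), $d_j(P_{t_j},a_i)\ge10$ for every $i\ne j$. By (4.1), the $t_j$ are distinct. Hence $k\le m+2$.

**$H$ is quasiconvex.** By (F1), the cosets of cells are uniformly quasiconvex. So there is $C$ such that any $x,y\in H$ are joined by a chain of at most $Cd_G(x,y)+C$ geodesics lying in the $C$-neighbourhood of $H$.

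On a geodesic with endpoints in $H$, let $u$ be a point farthest from $H$, at distance $r$. Move $2r$ along the geodesic in each direction, stopping at the endpoints if necessary, and then pass to nearest points $x,y\in H$. Then $d_G(x,y)\le 6r$. We obtain a geodesic polygon with $O(r+1)$ sides. One side contains $u$, and the others stay at distance at least $r-C$ from $u$. In a hyperbolic space, an $s$-gon is $O(\log s)$-slim, so $r$ is bounded.

Thus $H$ is quasiconvex, and Lemma 3.3 proves Theorem D. ∎

## 5. Treads for long edges

Let $B\le N$ be bordered and non-cyclic, with limit set $\Lambda_B$, convex hull $C_B$ and convex core $F_B=B\backslash C_B$. The components of $\mathbb S\setminus\Lambda_B$ are the *gaps*. The group $B$ acts freely, properly and cocompactly on their union.

We call $B$ *signed* if each component of $\partial F_B$, and hence each gap, has been given a sign, with both signs occurring. Let $z_B\in H_1(F_B)$ be the sum of the positive boundary curves. It is non-zero and equals the sum of the negative ones.

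For $\lambda\in\partial\mathcal C$, let $K=K(B,\lambda)$ be the union of the non-singleton $\lambda$-classes whose hulls meet $C_B$. Equivalently, $K$ is the set of endpoints of rays from $C_B$ that cross no leaf of $\tilde\lambda$.

Using rays from a compact fundamental domain, we see that $K=BK^0$ with $K^0$ compact. By (F6), $K\cap\Lambda_B=\emptyset$, and every boundary line of $C_B$ is crossed by a leaf. So $K$ meets every gap, and $K\cup\Lambda_B$ is a closed union of $\lambda$-classes.

Call $D\subset\mathbb S$ *admissible* for $(B,\lambda)$ if it is closed and $B$-invariant, contains $\Lambda_B$, and misses $K$.

**Lemma 5.1.** *Let $B$ be signed and $D$ admissible.*

1. *There are closed arcs $I_1,\dots,I_r\subset\mathbb S\setminus(K\cup\Lambda_B)$, each cut off by a generic leaf, whose $B$-translates are pairwise disjoint. The interiors of the translates cover $D\setminus\Lambda_B$ and meet every gap.*
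2. *Uncountably many generic leaves join gaps of opposite sign.*

*Proof.* (1) Let $(x_1,x_2)$ be a component of $\mathbb S\setminus(K\cup\Lambda_B)$. Then $x_1,x_2\in K$. Join them by a path made of a segment in $C_B$ and two rays crossing no leaf. A leaf separating $x_1$ from $x_2$ would meet the segment, and so would have an endpoint in $K\cap(x_1,x_2)$. Therefore $x_1\sim_\lambda x_2$.

Their class lies in $K$, so it misses $(x_1,x_2)$. Thus $x_1x_2$ is a leaf that bounds no polygon on that side. It is therefore a limit of generic leaves with both ends in $(x_1,x_2)$.

Modulo $B$, the set $D\setminus\Lambda_B$ is compact. So it meets finitely many such intervals, each in a compact set. Choose one large arc in each, and add an arc in any orbit of gaps not yet met.

(2) Suppose no leaf joins gaps of opposite sign. Then each class in $K$ has a single sign. Give each point of $C_B$ the sign of the class whose hull contains it. This function is locally constant, because a limit of rays crossing no leaf is another such ray and ends in a gap. Both signs occur, contradicting the connectedness of $C_B$. So some leaf joins gaps of opposite sign, and so do all nearby leaves. ∎

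For the rest of this section, fix mapping classes $f_k$ with $f_ko\to\lambda$ and $f_k^{-1}o\to\lambda'$, where $\lambda,\lambda'\in\partial\mathcal C$. A *line* is a lift of a simple closed geodesic. The group $\mathrm{Mod}(S,p)$ acts on lines through their endpoints.

**Lemma 5.2.** *Let $g_k$ be lifts of $f_k$. Along a subsequence, there are a $\lambda$-class $P$ and a $\lambda'$-class $P'$ such that:*

1. *for each endpoint $x$ of a line, $g_kx$ converges to a point of $P$, and $g_k^{-1}x$ to a point of $P'$;*
2. *every accumulation point $(x,y)$ of the graphs of the $g_k$ in $\mathbb S\times\mathbb S$ has $x\in P'$ or $y\in P$.*

*Proof.* Pass to a diagonal subsequence along which the sequences in (1) converge. If the line $m$ lifts the curve $a$, then $g_km$ lifts $f_ka$, and $f_ka\to\lambda$. By (F5), the limits of the two ends of $g_km$ lie in one $\lambda$-class.

If two lines cross, their limit pairs meet or are linked, so they give the same class. Any two lines are connected by a chain of crossing lines: use the lifts of a filling pair of curves. This gives $P$, and $P'$ is obtained symmetrically.

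Suppose $x\notin P'$ and $y\notin P$. Choose closed arcs $I$ around $x$ and $J$ around $y$, missing $P'$ and $P$ respectively, whose ends are endpoints of lines. For large $k$, the set $g_k(\partial I)$ misses $J$. If $g_kI$ meets $J$, it therefore contains $J$, and so $g_k^{-1}(\partial J)\subset I$. By (1), this fails for large $k$. ∎

**Lemma 5.3.** *Let $b$ and $c$ be generic leaves of $\tilde\lambda$ and $\tilde\lambda'$. Along a subsequence, there are lifts $g_k$ of $f_k$ such that $g_k^{-1}$ converges locally uniformly on the two components of $\mathbb S\setminus\partial b$ to the two different endpoints of $c$.*

*Proof.* Choose a line $m$ crossing $b$ and a line $m'$ crossing $c$. Let them lift the curves $a$ and $a'$. Let $A_1,A_2$ be small open arcs around the ends of $b$, separated by $m$. Infinitely many leaves of $\tilde\lambda$ run from $A_1$ to $A_2$. So by (F5), the number of lifts of $f_ka'$ that do so tends to infinity. These lifts are disjoint, and all cross $m$.

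Take any lifts $g_k$. Applying $g_k^{-1}$ turns these lines into lifts of $a'$, which are uniformly separated. So the segment $\sigma_k$ of $g_k^{-1}m$ between the outermost two has length tending to infinity. It lies in a lift of $f_k^{-1}a$, and $f_k^{-1}a\to\lambda'$.

After changing the lifts by elements of $N$, the segments $\sigma_k$ subconverge to a complete geodesic crossing no leaf of $\tilde\lambda'$. The $N$-translates of that geodesic accumulate on $c$, since half-leaves are dense. Changing the lifts again, we may assume $\sigma_k\to c$ on compact sets along a subsequence.

Then $m'$ eventually crosses $\sigma_k$. Being a lift of $a'$, it lies between the two outermost lines. Hence $g_km'$ runs from $A_1$ to $A_2$.

Shrinking $A_1,A_2$ and diagonalizing gives $g_km'\to b$ and $g_k^{-1}m\to c$. In Lemma 5.2 we then have $P=\partial b$ and $P'=\partial c$. So $g_k^{-1}$ eventually maps any compact arc of $\mathbb S\setminus\partial b$ close to a single end of $c$. The two ends of $m$ lie in different components and go to different ends of $c$, which finishes the proof. ∎

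Now fix signed subgroups $B,B'$, and sets $D,D'$ admissible for $(B,\lambda)$ and $(B',\lambda')$. For a given $k$, define the $N$-sets of *blocks*
$$\mathcal B=\{nB:n\in N\}\times\{\pm\},\qquad \mathcal B'=\{gB':g\text{ a lift of }f_k\}\times\{\pm\}.$$
For $\beta=(nB,\pm)$ put $\Lambda_\beta=n\Lambda_B$ and $D_\beta=nD$. For $\beta=(gB',\pm)$ put $\Lambda_\beta=g\Lambda_{B'}$ and $D_\beta=gD'$. Signs of gaps are transported in the same way. Note that $M(\mathcal B)=H_1(B)^2$ and $M(\mathcal B')=H_1(B')^2$.

**Proposition 5.4.** *For infinitely many $k$, there are an $N$-set $\mathcal R$ with bordered stabilizers and an equivariant surjection $\mathcal B\sqcup\mathcal B'\to\mathcal R$ such that:*

(a) *$M(\mathcal B)$ and $M(\mathcal B')$ each inject into $M(\mathcal R)$, and $(z_B,z_B)$ and $(z_{B'},z_{B'})$ have the same image;*

(b) *$D_{\beta_1}\cap D_{\beta_2}=\emptyset$ for distinct blocks $\beta_1,\beta_2$ with the same image.*

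*Proof.* Write $K'=K(B',\lambda')$. Steps 1–3 prove the proposition with (b) replaced by the weaker statement

(b′) $D_{\beta_1}\cap\Lambda_{\beta_2}=\emptyset$ for distinct blocks with the same image.

**Step 1: a finite cover.** Lemma 5.1(1) gives arcs $I_1,\dots,I_r$ for $D$, cut off by leaves $b_j$, and arcs $I'_1,\dots,I'_{r'}$ for $D'$. Choose closed arcs with $\check I_j\subset\operatorname{int}I_j$ and $I_j\subset\operatorname{int}\hat I_j$. Take them so close to $I_j$ that the translates of the $\check I_j$ still cover $D\setminus\Lambda_B$, and the translates of the $\hat I_j$ are still disjoint and miss $K\cup\Lambda_B$. Do the same for the $I'_j$.

By Lemma 5.1(2), choose generic leaves $c_1,\dots,c_r$ of $\tilde\lambda'$ in distinct $B'$-orbits, each joining gaps of $B'$ of opposite sign. Apply Lemma 5.3 to each pair $(b_j,c_j)$, passing to successive subsequences. Suppressing $k$, we get lifts $g_j$ of $f_k$ such that
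$$J'_j=g_j^{-1}(\mathbb S\setminus\operatorname{int}\hat I_j)\quad\text{and}\quad g_j^{-1}\check I_j$$
shrink to the two different ends of $c_j$. So for large $k$,
$$\Lambda_B\text{ and }\check I_j\text{ lie in gaps of }g_j\Lambda_{B'}\text{ of opposite sign.}\tag{5.1}$$

The arcs $J'_j$ shrink to points of $K'$ in distinct $B'$-orbits. So for large $k$, the $B'$-translates of all the $J'_j$ and $\hat I'_j$ are pairwise disjoint arcs in $\mathbb S\setminus\Lambda_{B'}$.

Symmetrically, we get lifts $g'_j$ of $f_k^{-1}$ and arcs $J_j=(g'_j)^{-1}(\mathbb S\setminus\operatorname{int}\hat I'_j)$, for $j\le r'$, with the corresponding properties.

Fix such a $k$ and a lift $f$ of $f_k$. Form two pieces:

* Remove from $\mathbb H$ the open half-planes over all $B$-translates of the $\hat I_j$ and $J_j$, and divide by $B$. This convex surface contains $F=F_B$.
* Do the same with the group $fB'f^{-1}$ and the arcs $f\hat I'_j$ and $fJ'_j$. This surface contains the convex core $F'$ of $fB'f^{-1}$.

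Each piece has $r+r'$ boundary lines. The element $g_jf^{-1}\in N$ carries $fJ'_j$ onto $\mathbb S\setminus\operatorname{int}\hat I_j$. The element $fg'_j\in N$ carries $J_j$ onto $\mathbb S\setminus\operatorname{int}f\hat I'_j$. Glue the boundary lines in pairs by these isometries.

The result is a connected hyperbolic surface without boundary, with a local isometry to $S$. It is complete, because the boundary lines are uniformly separated in the universal cover of each piece. So it is a cover of $S$ with finitely generated fundamental group.

In this cover $F$ and $F'$ are disjoint. Since the arcs of Lemma 5.1 meet every orbit of gaps, each boundary curve of either core is joined to the other core by an arc whose interior misses $F\cup F'$. By (F4), the union of $F$, $F'$ and these finitely many arcs embeds in a finite cover $S'$. In particular,
$$\text{every component of }S'\setminus(F\cup F')\text{ is adjacent to both }F\text{ and }F'.\tag{5.2}$$

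**Step 2: the tread.** Take $S'\setminus\operatorname{int}(F\cup F')$, two copies $F_\pm$ of $F$, and two copies $F'_\pm$ of $F'$. Attach $F_+$ and $F'_+$ along their positive boundary curves only. Attach $F_-$ and $F'_-$ along their negative boundary curves only.

This gives a compact hyperbolic surface $Y$ with geodesic boundary and a local isometry $Y\to S'$. Every component of $Y$ has boundary. Hence each component of $Y\times_S\mathbb H$ is simply connected, embeds as a convex subset of $\mathbb H$, and has bordered stabilizer.

Let $\mathcal R$ be the set of these components, so that $M(\mathcal R)=H_1(Y)$. The blocks correspond to the components of the preimages of $F_\pm$ and $F'_\pm$. Inclusion defines the map to $\mathcal R$.

By (5.2), each component of $Y\setminus(F_+\cup F_-)$ contains $F'_+$ or $F'_-$, and so contains a curve of $\partial Y$. Thus $H_2(Y,F_+\cup F_-)=0$, and $M(\mathcal B)$ injects. The same holds for $M(\mathcal B')$. The unattached boundary of each copy of $F$ represents $z_B$, and that of each copy of $F'$ represents $z_{B'}$. Since $[\partial Y]=0$, this proves (a).

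**Step 3: proof of (b′).** By symmetry and equivariance, take $\beta_1=(B,\pm)$. Let $R\subset\mathbb H$ be the convex component containing it. Normalize the covering $\mathbb H\to S'$ so that $C_B$ is the lift of $F$ used in Step 1. Then the hull of $g_j\Lambda_{B'}$ is a lift of $F'$.

By the construction of $Y$, no geodesic in $R$ enters this lift through a boundary line of one sign and leaves through one of the other sign. By (5.1), the limit set of $R$ therefore misses $\check I_j$. Since $R$ is $B$-invariant, its limit set misses $D\setminus\Lambda_B$.

Any other block in $R$ is a different component of the preimage of $F\cup F'$. It is at positive distance from $C_B$, so its limit set also misses $\Lambda_B$. This proves (b′).

**Step 4: proof of (b).** Choose increasing admissible sets $D^i\supset D$ whose interiors cover $\mathbb S\setminus(K\cup\Lambda_B)$, and likewise for $D'$. Apply Steps 1–3 to the $i$-th pair of sets, with indices $k_i\to\infty$. We claim that (b) holds for $D,D'$ when $i$ is large.

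Suppose not, and pass to a subsequence on which the types of the two offending blocks are constant. Denote their data by $B_1,K_1,D_1,D_1^i$ and $B_2,K_2,D_2,D^i_2$. Their relative position is an element $h_i$ satisfying
$$h_i\Lambda_{B_2}\cap D_1^i=\emptyset,\qquad h_i^{-1}\Lambda_{B_1}\cap D_2^i=\emptyset, \tag{5.3}$$
and there are $x_i\in D_2$ with $y_i=h_ix_i\in D_1$. If the types agree, then $h_i\in N$. Otherwise we order the blocks so that $h_i$ lifts $f_{k_i}$.

By (5.3), $x_i\notin\Lambda_{B_2}$ and $y_i\notin\Lambda_{B_1}$. Changing $h_i$ within $B_1h_iB_2$ and using cocompactness, we may assume
$$x_i\to x\in D_2\setminus\Lambda_{B_2},\qquad y_i\to y\in D_1\setminus\Lambda_{B_1}.$$

The $h_i$ have no constant subsequence $h$, since (5.3) would give $h\Lambda_{B_2}\subset K_1$, contrary to (F6). So along a subsequence there are finite sets $P,P'$ satisfying Lemma 5.2(2). They come from that lemma if the types differ. If $h_i\in N$, they are singletons given by the convergence property of $N$.

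Thus $y\in P$ or $x\in P'$. By symmetry, say $y\in P$. Choose $u\in\Lambda_{B_2}\setminus P'$. An accumulation point of $h_iu$ lies in $P$, and by (5.3) it lies in $K_1\cup\Lambda_{B_1}$. That set is a union of classes, so it contains $P$, and hence $y$. This contradicts $y\in D_1\setminus\Lambda_{B_1}$. ∎

## 6. Proof of Theorem A

### Walls of the vertex groups

**Lemma 6.1.** *Let $Q_0$ be Schottky, and let $H\le E_{Q_0}$ be quasiconvex of infinite index, with $H_0=H\cap N$ non-cyclic. Let $\hat\Lambda\subset\mathbb S$ be the preimage under $\pi_{Q_0}$ of the limit set of $H$. Let $\lambda\in\partial\mathcal C\setminus\partial Q_0$.*

1. *$H$ acts properly discontinuously on $\mathbb S\setminus\hat\Lambda$, and this set contains every $\lambda$-endpoint.*
2. *$H$ is quasiconvex in $E_Q$ for every Schottky group $Q\ge Q_0$.*
3. *Suppose $0\ne z\in H_1(H_0\backslash\mathbb H)$ has zero intersection with all closed curves. Then there is a signed $B\le H_0$ such that $H_1(B)\to H_1(H_0)$ is injective and sends $z_B$ to $z$, and $hK(B,\lambda)\cap K(B,\lambda)=\emptyset$ for all $h\in H_0\setminus B$.*

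*Proof.* (1) Proper discontinuity pulls back from the domain of discontinuity of $H$ in $\partial E_{Q_0}$.

By (F6) and (F7), $\pi_{Q_0}$ separates the two ends of every leaf of $\tilde\lambda$. Let $\Delta$ be a compact fundamental polygon for $N$. The leaves meeting $\Delta$ form a compact set. So whenever a leaf meets $n\Delta$, a geodesic of $E_{Q_0}$ joining the images of its ends passes uniformly close to $n$.

Suppose a half-leaf ends at $x\in\hat\Lambda$ and passes through the tiles $n_1\Delta,n_2\Delta,\dots$ in order. The $n_i$ stay near a geodesic ray to $\pi_{Q_0}(x)$, and hence near $H$. So they lie in finitely many right cosets of $H$, and therefore of $H_0$. Write $n_i=h_iu_i$ with $h_i\in H_0$ and $u_i$ in a finite set. The elements $h_i^{-1}h_{i+1}$ take finitely many values. Thus $x$ is a limit point of a finitely generated subgroup of $H_0$. This contradicts Lemma 3.1 and (F6).

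(2) By (F7), $\pi_Q$ factors through a continuous equivariant map $\partial E_{Q_0}\to\partial E_Q$. By (1), applied to each lamination in $\partial Q\setminus\partial Q_0$, this map is injective on the limit set of $H$. So $H$ acts as a uniform convergence group on its limit set in $\partial E_Q$. All those limit points are then conical, which implies quasiconvexity [Sw].

(3) Choose a finitely generated non-cyclic $B_0\le H_0$ carrying $z$, and write $K(B_0,\lambda)=B_0K^0$ with $K^0$ compact. By (1), only finitely many $h\in H_0$ have $hK^0\cap K^0\ne\emptyset$. Let $B$ be generated by these and $B_0$. Then $hBK^0\cap BK^0=\emptyset$ for $h\in H_0\setminus B$.

We claim $K(B,\lambda)=BK^0$. The union of the hulls of the classes in $K(B_0,\lambda)$ is connected, and it meets its translates by the generators of $B$. So the union of all its $B$-translates is connected. The hull of any non-singleton class outside $BK^0$ misses this union. The union then lies in one complementary half-plane of that hull, and by (F6) so does $C_B$. This proves the claim.

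It follows that no hull of a class meets two distinct $H_0$-translates of $C_B$. In particular, $F_B$ embeds in $H_0\backslash\mathbb H$, and a half-leaf that leaves $F_B$ never returns. By (F6), no complementary component of $F_B$ has compact closure. Thus $H_1(F_B)$ injects.

The class $z$ lies in the radical of the intersection form of $F_B$, so it is a sum of boundary curves. Declare these positive and the others negative. Both signs occur because $z\ne0$. ∎

### The Schottky groups

To prove Theorem A, it suffices to take any sequence of choices $(f_{e,k})_e$ with $f_{e,k}o\to\lambda_e$, and to prove the conclusion for infinitely many $k$. We usually suppress $k$. Let $Q^k(v)$ be the image of the fundamental group based at $v$.

Non-trivial elements of $Q_v$ fix no point of $\partial\mathcal C\setminus\partial Q_v$. So the laminations $q\lambda_e$, for $q\in Q_v$ and $e$ starting at $v$, are pairwise distinct.

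**Lemma 6.2.** *For large $k$, the homomorphism is injective and $Q^k(v)$ is Schottky. If $k_j\to\infty$ and $\zeta_j\in\partial Q^{k_j}(v)$, then $(\zeta_j)$ subconverges in $\partial\mathcal C$.*

*Proof.* Write $|g|=d(o,go)$, and write $(g|h)$ for the Gromov product of $go$ and $ho$ at $o$. Implied constants below are independent of $k$. For large $k$, edges $e,e'$ starting at $v$, and $q\in Q_v$, we have
$$(f_e|q)=O(1),\qquad (f_e|qf_{e'})=O(1)\ \text{ unless }(q,e')=(1,e).\tag{6.1}$$
The first bound holds because $\lambda_e$ lies outside the compact set $Q_vo\cup\partial Q_v$. It gives $(q|qf_{e'})\ge|q|-O(1)$, so hyperbolicity yields the second bound for all but a fixed finite set of $q$. For the remaining $q$, use $\lambda_e\ne q\lambda_{e'}$.

Let $g=q_0f_{e_1}q_1\cdots f_{e_m}q_m$ be the value of a reduced word. Put $x_0=o$, $x_j=q_0f_{e_1}\cdots q_{j-1}f_{e_j}o$, and $x_{m+1}=go$. By (6.1), for $1\le j\le m$ we have $d(x_{j-1},x_j)\ge|q_{j-1}|+|f_{e_j}|-O(1)$, and the Gromov product of $x_{j-1}$ and $x_{j+1}$ at $x_j$ is $O(1)$.

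Since $|f_e|\to\infty$, the local-to-global principle for broken geodesics gives $|g|\ge m+\sum|q_j|$ for large $k$. This proves the first assertion. The same principle shows that $q_0o$ and $x_1$ lie within $O(1)$ of $[o,go]$.

Hence each $\zeta_j$ either lies in $\partial Q_v$, or is the end of a uniform quasigeodesic from $o$ passing near $qo$ and $qf_eo$, for some $q\in Q_v$ and some $e$. If $(q,e)$ is constant along a subsequence, then $\zeta_j\to q\lambda_e$ there. Otherwise $(\zeta_j)$ subconverges to a point of $\partial Q_v$. ∎

We may assume that the action on the Bass–Serre tree $T$ has unbounded orbits. Otherwise the group is conjugate to some $Q_v$, and we are done.

### Choices independent of $k$

Put $G_v=E_{Q_v}$. If $Q_v\ne1$, take $H_v\le G_v$ and $z\in M(G_v/H_v)$ from Proposition 3.2, including its final assertion. The class $z$ has finite support, and $G_v$ permutes the $N$-orbits transitively. So there are finitely many $N$-orbits, and $z$ is non-zero on each. The group $H_v\cap N$ is then non-trivial, normal and of infinite index in the hyperbolic group $H_v$, so it is non-cyclic.

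If $Q_v=1$, take $H_v$ to be the group of a pair of pants and $z$ the class of one boundary curve.

Let $\Omega_v$ be a disjoint union of copies of $G_v/H_v$, chosen so that the number $s$ of $N$-orbits is the same for all $v$. Let $z_v\in M(\Omega_v)$ be the sum of the copies of $z$. Pick $N$-orbit representatives $\omega_{v,1},\dots,\omega_{v,s}$. For $\omega\in\Omega_v$, let $\hat\Lambda_\omega$ be the set of Lemma 6.1 for $\operatorname{Stab}(\omega)$.

For $e$ starting at $v$ and $i\le s$, apply Lemma 6.1(3) to $\operatorname{Stab}(\omega_{v,i})$, the lamination $\lambda_e$, and the $i$-th component of $z_v$. This gives a signed subgroup $B_{e,i}$. Write $K(B_{e,i},\lambda_e)=B_{e,i}K^0_{e,i}$ with $K^0_{e,i}$ compact. Choose a compact neighbourhood $L_{e,i}$ of $K^0_{e,i}$ in $\mathbb S\setminus\hat\Lambda_{\omega_{v,i}}$.

For $\beta=gB_{e,i}$ in $\bigsqcup_{e,i}G_v/B_{e,i}$, define
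$$\omega(\beta)=g\omega_{v,i},\quad K_\beta=gB_{e,i}K^0_{e,i},\quad L_\beta=gB_{e,i}L_{e,i},\quad U_\beta=gB_{e,i}\operatorname{int}L_{e,i},$$
$$V_\beta=\hat\Lambda_{\omega(\beta)}\cup\bigcup\{L_{\beta'}:\beta'\ne\beta,\ \omega(\beta')=\omega(\beta)\}.$$

Each fibre of $\beta\mapsto\omega(\beta)$ is finite modulo the stabilizer of its image point. So by Lemma 6.1(1), the translates of the $L_{e,i}$ making up $V_\beta$ are locally finite off $\hat\Lambda_{\omega(\beta)}$. In particular, $V_\beta$ is closed.

The sets $K_\beta$ in one fibre are pairwise disjoint. If the pairs $(e,gN)$ differ, the sets consist of endpoints of different laminations. If the pairs agree, this is Lemma 6.1(3).

We claim that the $L_{e,i}$ can be chosen so small that, for all large $k$,
$$\pi_{Q^k(v)}(L_{e,i})\cap\pi_{Q^k(v)}(V_\beta)=\emptyset\qquad\text{for }\beta=B_{e,i}.\tag{6.2}$$

Otherwise, shrink all the $L_{e,i}$ to the $K^0_{e,i}$ and let $k\to\infty$. Then (F7), Lemma 6.2 and local finiteness give a lamination $\zeta$ and points $x\sim_\zeta y$ with $x\in K_\beta$. The point $y$ lies in $\hat\Lambda_{\omega(\beta)}$, or in $K_{\beta'}$ for another $\beta'$ in the same fibre. So $y\notin K_\beta$, and $x\ne y$. By (F6), $\zeta=\lambda_e$. But $K_\beta$ is a union of $\lambda_e$-classes, a contradiction.

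Fix such $L_{e,i}$, and put $D_\beta=\mathbb S\setminus U_\beta$. For $\beta=B_{e,i}$ this set is admissible. By (6.2) and invariance, $V_\beta\subset D_\beta$.

### The graph

Choose an orientation of each edge of $\Gamma$. For each chosen $e$ and each $i\le s$, apply Proposition 5.4 to the sequence $f_{e,k}$, the subgroups $B_{e,i}$ and $B_{\bar e,i}$, and these admissible sets. Passing to successive subsequences, we get $N$-sets $\mathcal R_{e,i}$ for infinitely many $k$. Fix a large such $k$ and a base vertex $v_0$. Put $Q=Q^k(v_0)$, $G=E_Q$ and $\pi=\pi_Q$.

Let $\mathcal G_v$ be the set of lifts of values of words from $v_0$ to $v$. It is a single orbit for left multiplication by $G$, and it is right $G_v$-invariant. The vertices of $T$ over $v$ are $\mathcal G_v/G_v$. If $e$ starts at $v$, the half-edges over $e$ are $\mathcal G_v/N$, and right multiplication by $f_e$ gives the opposite half-edge.

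Define a graph $X$ over $T$ with the following cells:

* *wall vertices* $(\mathcal G_v\times_{G_v}\Omega_v)\times\{\pm\}$, for each $v$;
* *tread vertices* $\mathcal G_v\times_N\mathcal R_{e,i}$, for each chosen $e$ starting at $v$ and each $i$;
* *edges* $(\mathcal G_v/B_{e,i})\times\{\pm\}$, for each oriented $e$ starting at $v$ and each $i$.

The edge $(gB_{e,i},\pm)$ is attached to the wall vertex $([g,\omega_{v,i}],\pm)$. For a chosen $e$, the edges of types $(e,i)$ and $(\bar e,i)$ together form $\mathcal G_v\times_N(\mathcal B\sqcup\mathcal B')$. They are attached to tread vertices by the map of Proposition 5.4.

Conditions (2)–(4) of Lemma 3.3 hold by Lemmas 3.1 and 6.1(3) and Proposition 5.4, with the class $(z_v,z_v)$ over each vertex of $T$. All cell stabilizers are quasiconvex in $G$, by (F1) and Lemma 6.1(2). It remains to check condition (1).

Transporting by $\mathcal G_v$ gives each edge $\beta$ of $X$ sets $U_\beta$ and $\Lambda_\beta\subset V_\beta\subset D_\beta=\mathbb S\setminus U_\beta$. Here $\Lambda_\beta$ is the limit set of the stabilizer of $\beta$. For distinct edges $\beta,\beta'$:

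* if they share a wall vertex, then $U_{\beta'}\cup\Lambda_{\beta'}\subset V_\beta\subset D_\beta$;
* if they share a tread vertex, then $\Lambda_{\beta'}\subset D_{\beta'}\subset U_\beta$, by Proposition 5.4(b).

**$X$ is a forest.** Label an oriented edge $\beta$ by $U_\beta$ if it points to its tread vertex, and by $D_\beta$ otherwise. Along a reduced path the labels decrease, strictly at each wall vertex. So there is no cycle.

The same nesting gives a separation property. Let $\beta_0,\dots,\beta_m$ be the edges of a reduced path, and let $0<j<m$. Then
$$\text{one of }\Lambda_{\beta_0},\Lambda_{\beta_m}\text{ lies in }U_{\beta_j}\text{, and the other lies in }V_{\beta_j}.\tag{6.3}$$

**Component stabilizers are quasiconvex.** If $x\in U_\beta$ and $y\in V_\beta$, then every geodesic from $\pi x$ to $\pi y$ passes uniformly close to the coset $[\beta]$. To see this, translate by $G$ so that $\beta$ is one of finitely many edges and $x$ lies in a fixed copy of $L_{e,i}$. By (6.2), $\pi x$ and $\pi y$ then lie in fixed disjoint compact sets, so the geodesic meets a fixed ball.

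Let $H$ stabilize a component, and let $Z\subset\partial G$ be the union of the sets $\pi(\Lambda_\beta)$ over its edges. Let $\gamma$ be a geodesic from $p_0\in\pi(\Lambda_{\beta_0})$ to $p_m\in\pi(\Lambda_{\beta_m})$, where $\beta_0,\dots,\beta_m$ is a reduced path in the component. If both endpoints come from a single edge, $\gamma$ stays near the coset of that edge.

Otherwise, (6.3) gives points $p_j\in\gamma$ uniformly close to $[\beta_j]$, for $0<j<m$. The subpaths from $p_j$ to $p_{j+1}$ cover $\gamma$. Each stays uniformly near the quasiconvex coset of the vertex shared by $\beta_j$ and $\beta_{j+1}$. So $\gamma$ lies in a uniform neighbourhood of $H$.

The union of all geodesics with both ends in $Z$ is nonempty, quasiconvex and $H$-invariant, and it lies in a bounded neighbourhood of $H$. Therefore $H$ is quasiconvex. By Lemma 3.3, $Q$ is good. This proves Theorem A. ∎

## 7. Applications

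### Proof of Corollary B

For (1), take $\Gamma$ to be a rose with trivial vertex group, and let the $\lambda_e$ be the $2n$ fixed points of the $\phi_i$. For (3), take a single edge with vertex groups $Q_1,Q_2$ and $f_e=h^m$.

For (2), apply Theorem A to the rose. It gives an open set $\mathcal O\subset(\mathcal C\cup\partial\mathcal C)^{2n}$ containing every tuple of distinct boundary points, such that $\langle f_1,\dots,f_n\rangle$ is a good Schottky group whenever $(f_io,f_i^{-1}o)_i\in\mathcal O$.

By [MT, Theorem 1.1], the walk and the reflected walk converge almost surely to $\partial\mathcal C$, with non-atomic hitting measures $\nu$ and $\check\nu$. Write a walk of length $k$ as $w=uu'$, with independent halves. Almost sure convergence implies that $(w|u)$ and $(w^{-1}|u'^{-1})$ tend to infinity in probability. So $(wo,w^{-1}o)$ converges in law to $\nu\otimes\check\nu$. Since $\mathcal O$ is open and has full measure for $(\nu\otimes\check\nu)^{\otimes n}$, the portmanteau theorem finishes the proof. ∎

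### Proof of Theorem C

Suppose $Q_1,Q_2,\dots$ are pairwise non-conjugate groups of the kind described, with invariant subgraphs $W_k$. We may assume that they have the same rank, which is at least two. The $W_k$ embed quasi-isometrically in $\mathcal C$ with uniform constants, so they are uniformly hyperbolic.

Consider trees with a free cocompact $Q_k$-action and an equivariant map $\phi$ from their vertices to the vertices of $W_k$. The length of an edge is the $W_k$-distance between the images of its ends. Choose a tree and a map minimizing the total length of the quotient graph. We may assume that all valences are at least three.

Along a subsequence the quotient graph is constant, and each edge either has bounded length (*short*) or has length tending to infinity (*long*). Collapse the short edges to obtain $\Gamma$.

For each vertex $v$ of $\Gamma$, choose a subtree $T_v$ lifting the collapsed component, and a vertex $x_v\in T_v$. Put $\phi_v=\phi(x_v)$. The group $Q_v=\phi_v^{-1}\operatorname{Stab}(T_v)\phi_v$ is generated by elements of bounded word length, so we may assume it is independent of $k$. Since the $Q_k$ are non-conjugate, there is a long edge. Thus each $Q_v$ is conjugate to a proper free factor of $Q_k$, and is good.

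For a long edge $e$ from $v$ to $w$, choose a lift and an element $g\in Q_k$ so that the ends of the lift are within boundedly many short edges of $x_v$ and $gx_w$. Put $f_e=\phi_v^{-1}g\phi_w$ and $f_{\bar e}=f_e^{-1}$. The homomorphism of Theorem A then has image conjugate to $Q_k$.

Join $1$ to $f_e$ by a geodesic of $\phi_v^{-1}W_k$. By local finiteness, these paths subconverge to a ray in the Cayley graph whose image in $\mathcal C$ is a quasigeodesic. Hence, along a subsequence, $f_eo\to\lambda_e\in\partial\mathcal C$ for every oriented edge $e$. We check the hypotheses of Theorem A using minimality.

Suppose $\lambda_e\in\partial Q_v$. Then for large $k$, the geodesic from $1$ to $f_e$ passes within a fixed distance of elements $q\in Q_v$ arbitrarily far from $1$. Slide the initial end of $e$ through $T_v$ to the corresponding translate of $x_v$. This decreases the total length, a contradiction.

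Suppose $\lambda_e=q\lambda_{e'}$ for distinct oriented edges at $v$, possibly with $e'=\bar e$. At bounded cost, slide their initial ends so that they have lifts starting at $x_v$ whose far ends map near $\phi_vf_e$ and $\phi_vqf_{e'}$. The Gromov product of these two points at $\phi_v$ in $W_k$ tends to infinity. For any fixed $t$ and large $k$, folding the initial segments of length $t$ saves $t-O(1)$. This is again a contradiction.

So Theorem A applies, and $Q_k$ is good for large $k$, contrary to assumption. This proves the finiteness statement.

Statement (1) follows because groups of rank at most one are good. For (2), a group that is not good has a free factor of least rank that is not good. That factor is conjugate to one of finitely many non-trivial groups, so it contains a non-trivial element of bounded dilatation. ∎
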